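# A plane curve whose group contains every finitely presented group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an irreducible curve $C\subset\mathbb{CP}^2$, with only nodes and ordinary cusps, such that $\pi_1(\mathbb{CP}^2\setminus C)$ contains every finitely presented group. In particular, the group of a plane curve need not be residually finite, which answers a question going back to Zariski. We also show that every finitely presented group embeds in the fundamental group of a smooth complex projective surface. Hence there are Kähler groups with unsolvable word problem.

## 1. Introduction

Which groups occur as fundamental groups of complements of complex hypersurfaces? By Zariski's hyperplane section theorem, this is a question about plane curves. The twisted Alexander invariants of Cogolludo–Florens [CF] and Maxim–Wong [MW] study these groups through their linear representations, and they satisfy strong torsion and divisibility constraints. How much of the group can such invariants see? By Malcev's theorem, linear representations separate the elements of a finitely generated group exactly when it is residually finite. This leads to a question going back to Zariski [Za, Ch. VIII]:

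> Is $\pi_1(\mathbb P^2\setminus C)$ residually finite for every algebraic curve $C$?

### Previous results

The group of a nodal curve is abelian, by Fulton and Deligne [De]. Curves with nodes and cusps give braid groups modulo their centres [Mo], virtually solvable groups [Te], and many groups with non-abelian free subgroups [DOZ]. Ye and Zhu [YZ] proved residual finiteness and linearity in degree at most five, and record the general question as open.

More is known for smooth projective varieties. Their fundamental groups can fail to be residually finite (Toledo [To]) and can have exotic finiteness properties (Dimca–Papadima–Suciu [DPS]). Very recently Hu and Wu [HW] found infinite ones with no nontrivial finite quotient. These results do not produce plane curve complements. Llosa Isenrich and Tessera [LT] asked whether all Kähler groups have solvable word problem, and even whether all have an exponential isoperimetric function. For *singular* projective varieties, every finitely presented group occurs as a fundamental group (see [KK]).

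### New results

**Theorem A.** *There is an irreducible curve $C\subset\mathbb P^2$, whose singularities are nodes and ordinary cusps, such that $\pi_1(\mathbb P^2\setminus C)$ contains a copy of every finitely presented group. The same holds for $\pi_1(\mathbb P^2\setminus(C\cup\ell))$, for any line $\ell$ transverse to $C$.*

**Theorem B.** *There is a smooth connected complex projective surface whose fundamental group contains a copy of every finitely presented group.*

**Corollary.** *The groups in Theorems A and B are not residually finite, are not linear over any field, are not virtually torsion-free, and violate the Tits alternative. They have unsolvable word problem, so their Dehn functions have no recursive upper bound.*

Indeed, they contain the Baumslag–Solitar group $BS(2,3)$, all finite groups, Thompson's group $F$, and the Novikov–Boone groups. Section 6 gives a consequence for twisted Alexander polynomials.

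The proof has four steps.

- In §2 we encode a group by involutions attached to the edges of a graph.
- In §3 we realize the graph by complex lines in the complex 2-ball.
- In §4 we place this configuration in a compact ball quotient and prove Theorem B.
- In §5 we describe, up to a central kernel, the group of a discriminant attached to an arbitrary projective surface (Theorem 5.1). This gives Theorem A.

Several ideas are borrowed. Section 2 reproves a form of Slofstra's embedding theorem [S1], using his devices from [S2]. Removing totally geodesic divisors from an arithmetic variety is Toledo's idea [To]. The gluing in §4 is in the style of combination theorems such as [BC], and Lemma 4.2 is Kawamata's covering trick [Ka]. Theorem 5.1 is motivated by the work on branch curves in [ADKY] and [Li].

### The group to be embedded

By Higman [Hi], some finitely presented group contains all finitely presented groups. By Baumslag–Dyer–Miller [BDM], every finitely presented group embeds in a finitely presented acyclic group. We may therefore fix a finitely presented group $U$ that contains every finitely presented group and satisfies
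$$H_1(U;\mathbb Z)=H_2(U;\mathbb Z)=0.$$
It suffices to embed $U$. This group is perfect and all its central extensions split, so:

**(L)** *If $\widetilde G\to G$ is surjective with central kernel, then every embedding $U\hookrightarrow G$ lifts to an embedding $U\hookrightarrow\widetilde G$.*

We use throughout that adding a divisor back to a connected complex manifold kills exactly the normal closure of its meridians.

## 2. Networks of involutions

A *network* is a finite simple graph with all degrees in $\{1,2,3\}$, in which some vertices of degree 3 are *marked*. Its group $Q$ has a generator $q_e$ for each edge $e$, and the following relations:

- $q_e^2=1$ for every edge $e$;
- $q_eq_fq_g=1$ if $e,f,g$ are the edges at a marked vertex;
- $q_e=q_f$ if $e,f$ share an unmarked vertex.

Generators of adjacent edges commute. Subdividing edges by unmarked vertices does not change $Q$.

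**Proposition 2.1.** *The group $U$ embeds in the group of a network.*

*Proof.* For a group $W$, let $I(W)=\{a\in W:a^2=1\}$. Define two groups, each with generators indexed by $I(W)$:
$$T(W)=\big\langle\,[a]\ \big|\ [a]^2=1,\ \ [a][b][c]=1\text{ whenever }abc=1\,\big\rangle,$$
$$K(W)=\big\langle\,\{a\}\ \big|\ \{a\}^2=1,\ \ \{a\}\{b\}\{a\}=\{aba\}\,\big\rangle.$$
Both map naturally to $W$. If $a,b\in I(W)$ commute, then $[a][b]=[ab]=[b][a]$. The kernel of $K(W)\to W$ is central, because $g\{b\}g^{-1}$ depends only on $b$ and the image of $g$ in $W$.

Put $W'=(W\times W)\rtimes\langle t\rangle$, where the involution $t$ swaps the factors. Let $\delta:W\to W'$ be the diagonal embedding. Let $x,y\in I(W)$ and $z=xyx$.

*Step 1. If $y$ and $z$ commute, then $[\delta x][\delta y][\delta x]=[\delta z]$ in $T(W')$.*

The following elements lie in $I(W')$:
$$u_1=(x,x)t,\quad u_2=t,\quad u_3=(y,y)t,\quad u_4=(yx,xy)t,$$
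$$u_5=(yxy,x),\quad u_6=(yz,1),\quad u_7=(y,z).$$
They satisfy
$$u_1u_2=\delta x,\quad u_2u_3=\delta y,\quad u_5u_6=\delta x,\quad u_6u_7=\delta z,\quad u_3u_5=u_4,\quad u_1u_4=u_7.$$
Hence
$$[\delta x][\delta y][\delta x][\delta z]=[u_1][u_3][u_5][u_7]=[u_1][u_4][u_7]=1.$$

*Step 2. For $a\in I(W')$ write $\langle a\rangle=[\delta a]\in T(W'')$. Then $\{x\}\mapsto\langle(x,1)\rangle$ defines a homomorphism $K(W)\to T(W'')$.*

We no longer assume that $y$ and $z$ commute. The involution $w=(x,x)t$ conjugates $(y,1)$ to $(1,z)$, and $t$ conjugates $(1,z)$ to $(z,1)$. In each case the element commutes with its conjugate. So by Step 1, applied to $W'$, the element
$$\langle t\rangle\langle w\rangle=\langle(x,x)\rangle=\langle(x,1)\rangle\langle(1,x)\rangle$$
conjugates $\langle(y,1)\rangle$ to $\langle(z,1)\rangle$. Since $\langle(1,x)\rangle$ commutes with $\langle(y,1)\rangle$, this is the required relation.

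*Step 3.* Take $W=U'$. The normal subgroup generated by $I(W)$ contains $(g,g^{-1})=\big((g,g^{-1})t\big)\,t$ for each $g\in U$. It therefore contains the commutator $([g,h],1)$ of this element with $(h,1)$. As $U$ is perfect, it contains $U\times1$.

By (L), $U\times 1$ lifts to $K(W)$. The resulting map $U\to T(W'')$ is injective, since its composite with $T(W'')\to W''$ is injective. As $U$ is finitely presented, this map factors through the group defined by some finite part of the presentation of $T(W'')$. Thus $U$ embeds in a group with finitely many generators, relations saying that their squares are trivial, and finitely many relations $abc=1$.

For each relation $abc=1$, take a marked vertex joined to three new unmarked vertices labelled $a,b,c$. For each generator, join all vertices with that label in a path. If the generator occurs in no such relation, add an isolated edge instead. This network has the required group. ∎

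## 3. Realizing a network in the complex ball

We use the Siegel model of the ball,
$$\mathbb B=\{(z,w)\in\mathbb C^2:\operatorname{Re}w>|z|^2\}\subset\mathbb P^2.$$
Suppose that each vertex $v$ of a network is assigned a point $p_v\in\mathbb B$. Suppose also that these points are distinct, and that adjacent vertices have different $z$-coordinates. For an edge $e=vv'$, the complex line through $p_v$ and $p_{v'}$ is the graph $w=\alpha_e(z)$ of an affine function. Let $H_e$ be its intersection with $\mathbb B$. Define the *cut*
$$S_e=\{(z,w):\operatorname{Re}w\ge|z|^2,\ \ \alpha_e(z)-w\in[0,\infty)\}.$$
It is compact and contains the closure of $H_e$. We call $(p_v)$ a *realization* if:

- **(R1)** $S_e\cap S_f=\emptyset$ whenever $e$ and $f$ have no common vertex;
- **(R2)** $p_v\notin S_e$ whenever $v$ is not a vertex of $e$.

By compactness, these conditions persist under small perturbations of the points $p_v$.

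**Lemma 3.1.** *Every network has a subdivision that admits a realization.*

*Proof.* We first draw the graph in $\mathbb R^3$, with coordinates $(x,y,t)$, so that $dt=x\,dy$ along it. Number the vertices $1,\dots,m$. To an edge $ij$ with $i<j$, assign the segment
$$\{(i+j,\ y,\ (i+j)y-ij):i\le y\le j\}.$$
To a vertex $i$, assign the smallest segment, possibly a point, containing the points $(i+j,i,i^2)$ for all neighbours $j$ of $i$.

Different edge segments are disjoint, since $i+j$ and $ij$ determine $\{i,j\}$. Different vertex segments are disjoint. The edge segment $ij$ meets the vertex segment $k$ only if $(k-i)(k-j)=0$. Since degrees are at most 3, the union of all these segments is a subdivision of the graph.

Each segment projects injectively to an axis-parallel segment with integer endpoints in the plane of $z=x+\sqrt{-1}\,y$. Subdivide into edges of projected length $h=1/N$, with $N$ large. To a vertex $v=(x,y,t)$ of this subdivision, assign
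$$p_v=\Big(z,\ |z|^2+\tfrac{h^2}{100}+\sqrt{-1}\,(4t-2xy)\Big).$$
Let $e$ be an edge whose projection has midpoint $a\in\mathbb C$, and put $r^2=h^2/4+h^2/100$. Along $e$ we have $d(4t-2xy)=2\operatorname{Im}(\bar a\,dz)$. It follows that, for some real constant $\theta$,
$$\alpha_e(z)=2\bar az-|a|^2+r^2+\sqrt{-1}\,\theta,\qquad \operatorname{Re}\alpha_e(z)-|z|^2=r^2-|z-a|^2 .$$
So $S_e$ lies over the disc $|z-a|\le r$, where $r<0.51h$, and $S_e$ has diameter $O(h)$.

For edges and vertices lying on disjoint segments of the original drawing, (R1) and (R2) therefore hold once $N$ is large. Otherwise they lie on a single segment, or on two segments that meet and have perpendicular projections. In that case the projected midpoints of disjoint edges are at distance at least $h\sqrt{10}/2>2r$. A projected vertex is at distance at least $h\sqrt5/2>r$ from the projected midpoint of any edge not containing it. So (R1) and (R2) hold here too. ∎

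Fix a realization of a network with group $Q$, and put $A=\bigcup_eH_e$. The lines $H_e$ are distinct, they meet only at the prescribed points $p_v$, and their boundary circles are pairwise disjoint.

At a vertex $v$ of degree $k$, the local fundamental group of $\mathbb B\setminus A$ at $p_v$ is
$$L_v=\langle a_1,\dots,a_k\mid c=a_1\cdots a_k\text{ is central}\rangle,$$
where the $a_i$ are meridians of the $k$ lines. We make the following blow-ups, and declare some of the exceptional curves *filled*.

- If $k=1$, do nothing.
- If $k=2$, or if $v$ is marked, blow up $p_v$. The exceptional curve is filled. Its meridian is $c$.
- If $k=3$ and $v$ is unmarked, blow up $p_v$, and then the three points where the exceptional curve meets the lines. The last three exceptional curves are filled. Their meridians are $ca_1,ca_2,ca_3$.

Let $\Omega$ be $\mathbb B$, or an open hyperbolic ball containing the base point and all the $p_v$. Let $\Lambda(\Omega)$ be the quotient of $\pi_1(\Omega\setminus A)$ by the squares of the meridians of the $H_e$ and by the meridians of the filled curves.

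**Proposition 3.2.** *There are homomorphisms $\psi:Q\to\Lambda(\mathbb B)$ and $\varphi:\Lambda(\mathbb B)\to Q$ with $\varphi\psi=\mathrm{id}$. At every point of $\mathbb B$, the local fundamental group of $\mathbb B\setminus A$ has image of exponent at most 2 under $\varphi$.*

*Proof.* Each cut meets $\mathbb B\setminus A$ in a closed real hypersurface without boundary, and different cuts lie in different real hyperplanes. To a generic loop, assign the word that records a letter $q_e$ at each crossing of $S_e$. A generic homotopy changes this word only by inserting or deleting $q_e^2$, and by permuting consecutive letters whose cuts have a common point. Such letters commute by (R1). This defines $\varphi:\pi_1(\mathbb B\setminus A)\to Q$.

By (R2), $\varphi$ maps $L_v$, up to conjugacy, to the abelian group generated by the $q_e$ with $e\ni v$, and it sends each $a_i$ to the corresponding generator. Hence $\varphi$ factors through $\Lambda(\mathbb B)$, and the last assertion holds.

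To define $\psi$, take the base point in the convex set $\mathbb B_\infty=\mathbb B\cap\{\operatorname{Re}w>w_0\}$, where $w_0$ is so large that $\mathbb B_\infty$ misses all cuts. For $p\in\mathbb B$, the ray $\{p+(0,s):s\ge0\}$ stays in $\mathbb B$ and eventually lies in $\mathbb B_\infty$. It meets $H_f$ exactly when $p\in S_f$.

Let $e=vv'$, and let $p$ lie in the open segment $(p_v,p_{v'})\subset H_e$. We claim that $p\notin S_f$ for every $f\ne e$. If $f$ is disjoint from $e$, this is (R1). If $f$ contains $v$, say, then $\alpha_f(z)-w$ is affine along the segment and vanishes at $p_v$. Its value at $p_{v'}$ is not in $[0,\infty)$, by (R2), so neither is its value at $p$.

Let $m_e$ be the loop that comes from $\mathbb B_\infty$ along the ray towards $p$, circles $H_e$ once near $p$, and returns. By the claim, its class is independent of $p$, and $\varphi(m_e)=q_e$.

The open ray from $p_v$ misses $A$, so it defines a homomorphism $L_v\to\Lambda(\mathbb B)$. Letting $p$ approach $p_v$, we see that for each $e\ni v$ the element $m_e$ is the image of a meridian of $H_e$ in $L_v$. Modulo the imposed relations, $L_v$ becomes $\langle a_1,a_2,a_3\mid a_i^2,\ a_1a_2a_3\rangle$ if $v$ is marked. If $v$ is unmarked, it becomes $\mathbb Z/2$, with all the $a_i$ equal. Both groups are abelian, so the choice of local meridians does not matter. Thus the $m_e$ satisfy the relations of $Q$, and we set $\psi(q_e)=m_e$. ∎

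## 4. Proof of Theorem B

### 4.1. From orbifolds to surfaces

**Lemma 4.1.** *Let $B$ be a curve on a smooth connected projective surface $S$, and let $E$ be a smooth very ample curve transverse to $B$. Then the meridians of $E$ are central in $\pi_1(S\setminus(B\cup E))$.*

*Proof.* This is standard; compare [No]. Choose a tubular neighbourhood $T$ of $E$ that meets $B$ in fibres. Then $T\setminus(B\cup E)$ is an oriented punctured-disc bundle, so the meridian is central in its fundamental group. A general member $E'\in|E|$ close to $E$ lies in $T$. By the Lefschetz theorem for smooth quasi-projective varieties [GM], $\pi_1(E'\setminus(B\cup E))$ surjects onto $\pi_1(S\setminus(B\cup E))$. Hence so does $\pi_1(T\setminus(B\cup E))$. ∎

For a simple normal crossing divisor $B$ on $S$, let $G(S,B)$ be the quotient of $\pi_1(S\setminus B)$ by the squares of all meridians.

**Lemma 4.2.** *If $U$ embeds in $G(S,B)$, then $U$ embeds in the fundamental group of a smooth connected projective surface.*

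*Proof.* Let $B_1,\dots,B_k$ be the components of $B$. Choose a line bundle $\mathcal L$ such that each $\mathcal L^2(-B_i)$ is very ample. Choose general members $E_{i1},E_{i2}\in|\mathcal L^2(-B_i)|$, and put $B^+=B+\sum E_{ij}$. By Lemma 4.1, the surjection $G(S,B^+)\to G(S,B)$ has central kernel. By (L), $U$ embeds in $G(S,B^+)$.

The double covers branched along the divisors $B_i+E_{ij}$ define a homomorphism $G(S,B^+)\to(\mathbb Z/2)^{2k}$. It sends a meridian of $E_{ij}$ to the basis vector $e_{ij}$, and a meridian of $B_i$ to $e_{i1}+e_{i2}$. Any two of these vectors are independent.

Let $Y$ be the normalization of $S$ in the corresponding connected cover of $S\setminus B^+$. Over $B^+$, the map $Y\to S$ has local form $(x^2,y)$ or $(x^2,y^2)$. Thus $Y$ is smooth and projective, and $\pi_1(Y)$ is the kernel of this homomorphism. The kernel contains the perfect group $U$. ∎

### 4.2. An arithmetic quotient

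Choose a network whose group $Q$ contains $U$, and subdivide it so that it has a realization. It remains to embed $Q$ in some $G(S,B)$.

Let $F=\mathbb Q(\sqrt{-1},\sqrt2)$, with ring of integers $\mathcal O$. Consider the Hermitian form
$$\mathsf h=|u_1|^2+|u_2|^2-\sqrt2\,|u_0|^2,$$
and identify $\mathbb B$ projectively with its ball of negative lines. The form becomes definite when $\sqrt2$ is replaced by $-\sqrt2$, so $\Gamma_0=SU(\mathsf h,\mathcal O)$ is a cocompact lattice [BHC]. For $n\ge3$, its principal congruence subgroup $\Gamma(n)$ is torsion-free, and $\Gamma(n)\backslash\mathbb B$ is a smooth projective surface.

The $F$-rational points are dense in $\mathbb B$, so we may assume that all the $p_v$ are $F$-rational. Then $H_e=r_e^\perp\cap\mathbb B$ for some $r_e\in\mathcal O^3$.

Only finitely many vectors $r\in\Gamma_0r_e$ have $r^\perp$ meeting a given compact subset of $\mathbb B$. Indeed, such vectors are integral and have fixed norm. They are bounded at the first archimedean place, because the orthogonal complement of a negative line is definite. They are bounded at the other place because the form is definite there.

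We now make three choices, in this order.

**The ball $\Omega$.** The group $\Lambda(\mathbb B)$ is the direct limit of the groups $\Lambda(\Omega)$, and $Q$ is finitely presented. Choose a relatively compact open ball $\Omega$ such that $\psi$ factors through $\Lambda(\Omega)$.

**The radius $R$.** Let $\operatorname{pr}_e:\mathbb B\to H_e$ be the orthogonal projection. In unit ball coordinates with $H_e=\{z_2=0\}$, it is $(z_1,z_2)\mapsto z_1$. It is a disc bundle, does not increase distances, and commutes with the stabilizer of $H_e$. Fix $o_e\in H_e$ and put
$$f_e(p)=\operatorname{dist}(\operatorname{pr}_e(p),o_e).$$
As $R\to\infty$, the set $\{f_e\ge R\}$ shrinks, in the closed unit ball, to the circle $\partial H_e$. These circles are pairwise disjoint. Choose $R$ so that the sets $\{f_e\ge R\}$ are pairwise disjoint, and so that $\{f_e\ge R\}$ misses $\Omega$ and every $H_{e'}$ with $e'\ne e$.

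**The lattice $\Gamma$.** Let $\Gamma=\Gamma(n)$, and let $\Gamma_e$ be the stabilizer of $H_e$ in $\Gamma$. For large $n$, the following hold for every $e$:

- **(a)** Every nontrivial element of $\Gamma$ moves $o_e$ by more than $2R+6$.
- **(b)** If $\gamma\in\Gamma$ and $\gamma H_e$ meets $\Omega$, then $\gamma\in\Gamma_e$.

For (a), only finitely many nontrivial elements of $\Gamma_0$ must be excluded. For (b), the vector $\gamma r_e$ lies in a finite set independent of $n$ and is congruent to $r_e$ modulo $n$. So it equals $r_e$ when $n$ is large.

Put $X=\Gamma\backslash\mathbb B$. The translates of $H_e$ form a locally finite family and $X$ is compact. Hence $\Sigma_e=\Gamma_e\backslash H_e$ is a compact hyperbolic Riemann surface, and the image $D$ of $A$ in $X$ is an algebraic curve. By (a) and (b), the images $\bar p_v\in X$ of the $p_v$ are distinct, and the preimage of $D$ meets $\Omega$ exactly in $A\cap\Omega$.

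Perform at each $\bar p_v$ the blow-ups prescribed in §3, and resolve the other singularities of $D$. We obtain a surface $S$ on which the total transform of $D$ has simple normal crossings. Let $B$ be the union of its components other than the filled curves.

**Proposition 4.3.** *The group $Q$ embeds in $G(S,B)$.*

*Proof.* We construct a covering space of $X$ over which the monodromy $\varphi$ extends.

*Step 1: the covering.* By (a), the set $\{f_e\le R+3\}$ embeds in $\Gamma_e\backslash\mathbb B$. Let $N_e$ be the complement in $\Gamma_e\backslash\mathbb B$ of the image of $\{f_e\le R\}$. Put
$$N_0=\{p\in\mathbb B:f_e(p)<R+3\text{ for all }e\},\qquad T_e=\{R<f_e<R+3\}.$$
The $T_e$ are pairwise disjoint open subsets of $N_0$, and $T_e$ is also an open subset of $N_e$. Glue each $N_e$ to $N_0$ along $T_e$. The result is a Hausdorff Riemannian manifold $M$ with a local isometry to $X$.

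The functions $f_e$ are 1-Lipschitz and the collars $T_e$ have width 3. So every point of $M$ lies in a piece $N_0$ or $N_e$ that contains the whole closed unit ball about it, taken in $\mathbb B$ or in $\Gamma_e\backslash\mathbb B$ respectively. Hence $M$ is complete. Replace $M$ by its component containing $\Omega$. Then $M\to X$ is a connected covering.

The sets $H_e\cap N_0$ and $\Sigma_e\cap N_e$ glue to a copy of $\Sigma_e$ in $M$. Let $\Sigma$ be the union of these compact curves. It agrees with $A$ on $N_0$ and with $\Sigma_e$ on $N_e$. We have:

$(*)$ *The only point of $\Sigma$ lying over $\bar p_v$ is $p_v\in\Omega$.*

Indeed, suppose that a point of $\Sigma_e$ is represented by $\gamma p_v\in H_e$, with $\gamma\in\Gamma$. Then $\gamma^{-1}H_e$ meets $\Omega$, so $\gamma\in\Gamma_e$ by (b), and the point is $p_v$.

*Step 2: extending the monodromy.* The homomorphism $\varphi$ defines a principal $Q$-bundle on $\mathbb B\setminus A$, which we restrict to $N_0\setminus A$.

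The space $N_e\setminus\Sigma_e$ is an oriented punctured-disc bundle over $\Sigma_e$ minus a disc. Therefore
$$\pi_1(N_e\setminus\Sigma_e)=\mathrm{Free}(x_1,y_1,\dots,x_g,y_g)\times\langle\mu\rangle,\qquad \pi_1(T_e\setminus H_e)=\langle\partial\rangle\times\langle\mu\rangle,$$
where $g\ge2$, $\mu$ is the meridian, and $\partial=\prod[x_i,y_i]$.

Let $Z_e\subset Q$ be the monodromy group of our bundle over $T_e\setminus H_e$. It is abelian. Let $\bar\partial,\bar\mu\in Z_e$ be the images of $\partial,\mu$. Pushing out the integral Heisenberg group gives a central extension $Z_e^+$ of $\mathbb Z^2$ by $Z_e$, containing elements $\xi,\eta$ with $[\xi,\eta]=\bar\partial$. The monodromy extends to $\pi_1(N_e\setminus\Sigma_e)\to Z_e^+$ by
$$x_1\mapsto\xi,\qquad y_1\mapsto\eta,\qquad\mu\mapsto\bar\mu,\qquad x_i,y_i\mapsto1\quad(i>1).$$

Let $Q^+$ be obtained from $Q$ by successively amalgamating each $Z_e^+$ along $Z_e$. Then $Q$ embeds in $Q^+$. The induced $Q^+$-bundles on the pieces are isomorphic over the overlaps, and there are no triple overlaps. They glue to give a homomorphism
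$$\varphi^+:\pi_1(M\setminus\Sigma)\to Q^+$$
that agrees with $\varphi$ on $\pi_1(\Omega\setminus A)$. Its local monodromy group at each point of $M$ has exponent at most 2.

*Step 3: the relations.* Write $G(S,B)=\pi_1(X\setminus D)/\mathcal K$. The subgroup $\mathcal K$ is normally generated by the meridians of the filled curves and the squares of the meridians of $B$.

Let $M^\circ\subset M\setminus\Sigma$ be the preimage of $X\setminus D$. It is a connected covering of $X\setminus D$. Each meridian just mentioned can be shrunk into an arbitrarily small neighbourhood of a point of $X$. So all its lifts to $M^\circ$ are closed loops, and each can be shrunk towards a point of $M$. In particular $\mathcal K\subset\pi_1(M^\circ)$, and $\mathcal K$ is normally generated in this group by the lifts of the relators.

The map $\varphi^+$ kills the lifted squares, by the last sentence of Step 2. A lifted meridian of a filled curve lies near a point $m\in M$ over some $\bar p_v$. If $m\notin\Sigma$, this loop is null-homotopic in $M\setminus\Sigma$. If $m\in\Sigma$, then $m=p_v$ by $(*)$, and the loop is killed by $\varphi$. Thus $\varphi^+(\mathcal K)=1$.

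The composite
$$Q\xrightarrow{\ \psi\ }\Lambda(\Omega)\longrightarrow\pi_1(M^\circ)/\mathcal K\xrightarrow{\ \varphi^+\ }Q^+$$
is the inclusion. Hence $Q$ embeds in $\pi_1(M^\circ)/\mathcal K$, which is a subgroup of $G(S,B)$. ∎

Proposition 4.3 and Lemma 4.2 prove Theorem B.

## 5. From projective surfaces to plane curves

Let $Y$ be any smooth connected projective surface. Let $L$ be a power of a very ample line bundle, so high that $d=c_1(L)^2\ge3$ and that sections of $L$ realize arbitrary 3-jets at any three distinct points. Put
$$V=H^0(Y,L\oplus L).$$
A zero $y$ of $s\in V$ is *degenerate* if $ds(y)$ is not invertible. Let $\Delta\subset V$ be the cone of sections with a degenerate zero, and put $G=\pi_1(V\setminus\Delta)$. A section outside $\Delta$ has exactly $d$ zeros.

Let $P\to Y$ be the principal $GL_2(\mathbb C)$-bundle of isomorphisms $T_yY\to(L\oplus L)_y$, and put $\Pi=\pi_1(P)$. Since the structure group is connected, $\Pi$ is a central extension of $\pi_1(Y)$.

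Each zero $y$ of a section $s\notin\Delta$ gives a point $ds(y)\in P$. The preimages of these $d$ points in the universal cover of $P$ form a free $\Pi$-set with $d$ orbits. Its monodromy is a homomorphism
$$\rho:G\to\Pi^d\rtimes\mathfrak S_d .$$

**Theorem 5.1.** *The kernel of $\rho$ is central in $G$, and the image of $\rho$ contains $[\Pi,\Pi]^d$.*

### 5.1. The discriminant

A zero has *type $A_k$* if its local algebra is $\mathbb C[b]/(b^{k+1})$. In the space of 3-jets at a fixed point:

- degenerate zeros form an irreducible set of codimension 3;
- those not of type $A_1$ have codimension 4;
- those of neither type $A_1$ nor type $A_2$ have codimension 5.

The point varies in two dimensions, and conditions at up to three distinct points are independent. It follows that $\Delta$ is an irreducible hypersurface. Moreover, outside a set of codimension at least 3 in $V$, the degenerate zeros of a section in $\Delta$ consist of one $A_1$, two $A_1$'s, or one $A_2$.

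Near such a zero, one component of the section cuts out a smooth curve. By Weierstrass preparation and a translation, the other component restricts to this curve as a unit times $b^2+u$ or $b^3+ub+u'$. Here the coefficients depend holomorphically on the section. By the jet hypothesis, they are part of a coordinate system on $V$. In the three cases, $\Delta$ therefore has local equation
$$u=0,\qquad u_1u_2=0,\qquad 4u^3+27u'^2=0.\tag{1}$$
In the first two cases the local fundamental group of the complement is abelian.

Since $V$ is simply connected and $\Delta$ is irreducible, the meridians of $\Delta$ form one conjugacy class, which generates $G$.

### 5.2. Following two zeros

Let $P_2\subset P\times P$ consist of the pairs lying over distinct points of $Y$. Its complement has complex codimension 2, so $\pi_1(P_2)=\Pi^2$. Consider the finite covering
$$\mathcal Z=\{(s,y,y'):s\notin\Delta,\ y\ne y',\ s(y)=s(y')=0\}$$
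of $V\setminus\Delta$, and the map $\mathcal Z\to P_2$ given by $(ds(y),ds(y'))$.

This map exhibits $\mathcal Z$ as a Zariski open subset of a bundle of affine spaces over $P_2$. It meets every fibre, since a degenerate zero at some third point is a condition of codimension at least 1. So $\mathcal Z$ is connected, and $\mathcal Z\to P_2$ is smooth and surjective with connected fibres. For such a morphism of smooth varieties, Nori's lemma [No, Lemma 1.5] gives an exact sequence
$$\pi_1(\mathcal Z_j)\to\pi_1(\mathcal Z)\to\Pi^2\to1,\tag{2}$$
where $\mathcal Z_j$ is the fibre over any point $j$ of a dense Zariski open set $P_2^\circ\subset P_2$.

We can now prove the assertion about the image of $\rho$. The group $G$ is 2-transitive on the $d$ orbits, and the subgroup preserving each of two given orbits acts on them through all of $\Pi^2$. A meridian exchanges two orbits and fixes the others pointwise.

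Choose a meridian $x$ exchanging orbits 1 and 2. Given $g\in\Pi$, choose $h\in G$ acting as $g$ on orbit 1 and trivially on orbit 2. Then $hxh^{-1}x^{-1}$ acts as $g$ on orbit 1, preserves orbit 2, and fixes the other orbits pointwise. Construct a similar element for $g'\in\Pi$ using orbits 1 and 3. The commutator of these two elements has image $([g,g'],1,\dots,1)$. By transitivity, $\rho(G)\supset[\Pi,\Pi]^d$.

An element of $\ker\rho$ lifts to a loop in $\mathcal Z$ with trivial image in $\Pi^2$. Thus (2) also gives
$$\ker\rho\ \subset\ \operatorname{im}\big(\pi_1(\mathcal Z_j)\to G\big)\qquad(j\in P_2^\circ).\tag{3}$$
We will let the two zeros collide, and show that the resulting meridian centralizes the right side of (3).

### 5.3. Letting the two zeros collide

Choose coordinates $(a,b)$ on a polydisc centred at a point $c\in Y$, and a holomorphic frame of $L\oplus L$ there. For $\epsilon=u^2\ne0$, the local section $(a,b^2-\epsilon)$ has zeros $(0,\pm u)$. Its differentials at these zeros define a point $j(u)\in P_2$.

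We can arrange that $j(u_0)\in P_2^\circ$ for some $u_0$. To do so, take a point of $P_2^\circ$ over two nearby points of $Y$. Choose coordinates in which these points are $(0,\pm u_0)$, and then choose a frame with the required values at them. By analyticity, there is a sequence $u_n\to0$ with $j(u_n)\in P_2^\circ$. Put $\epsilon_n=u_n^2$.

Write a section locally as $s=s^+(a,b^2)+b\,s^-(a,b^2)$. For small $\epsilon$, including $\epsilon=0$, define
$$V_\epsilon=\{s\in V:\ s^+(0,\epsilon)=0,\ \ s^-(0,\epsilon)=0,\ \ ds^-(0,\epsilon)=0\}.$$
At $\epsilon=0$ these conditions say that the coefficients of $1,b,ab,b^3$ vanish, so they are independent. The $V_\epsilon$ therefore form a holomorphic vector bundle $\mathcal V$ over a small disc. Fix a trivialization $\iota_\epsilon:V_0\to V_\epsilon$ with $\iota_0=\mathrm{id}$. Let $\Delta'\subset\mathcal V$ be the preimage of $\Delta$.

Put $\beta=b^2-\epsilon$. Each $s\in V_\epsilon$ has the form
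$$s=\mathsf M\binom a\beta+O\big(|(a,\beta)|^2\big),\qquad\mathsf M=(m_{ik})=ds^+(0,\epsilon).\tag{4}$$
The remainder is holomorphic in $a,\beta,b$, regarded as independent variables. The function $\epsilon$ and the four entries of $\mathsf M$ are part of a coordinate system on $\mathcal V$.

Every $s\in V_{u^2}$ vanishes at $(0,\pm u)$. Also $\mathcal Z_{j(u)}\subset V_{u^2}\setminus\Delta$. So (3) gives
$$\ker\rho\ \subset\ \operatorname{im}\big(\pi_1(V_{\epsilon_n}\setminus\Delta)\to G\big).\tag{5}$$
Since $\ker\rho$ is normal, this holds for every base point in the connected space $V_{\epsilon_n}\setminus\Delta$.

If $s\in V_0$ and $\det\mathsf M\ne0$, then by (4) the zero $c$ has type $A_1$. Call $s$ *ordinary* if, in addition, it has no other degenerate zero. Ordinary sections form a dense Zariski open subset of $V_0$. By the counts in §5.1, outside a subset of codimension at least 2 in $V_0$, a non-ordinary section either has $\det\mathsf M=0$ or has exactly two degenerate zeros, both of type $A_1$.

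The next lemma deals with the quadric $\det\mathsf M=0$. By the same counts, we can choose $s^*\in V_0$ with 3-jet $(b^2,a^2)$ at $c$ and with no other degenerate zero.

**Lemma 5.2.** *The point $(0,s^*)$ has a neighbourhood $\mathcal W$ in $\mathcal V$ such that $\pi_1(\mathcal W\setminus\Delta')$ is abelian.*

*Proof.* The zero of $s^*$ at $c$ has multiplicity 4. So a nearby section lies outside $\Delta$ exactly when it has four distinct zeros near $c$. All functions below depend holomorphically on $(\epsilon,s)$.

At $s^*$ we have $\mathsf M=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Put
$$\lambda=-m_{11}/m_{12},\qquad\sigma=m_{21}+m_{22}\lambda.$$
Then $\epsilon,\sigma,\lambda$ vanish at $(0,s^*)$ and have independent differentials there.

Treat $a,\beta,b$ as independent variables in (4). By the implicit function theorem, the equation $s_1=0$ gives $\beta=a\big(\lambda+a\,\phi(a,b)\big)$ for a holomorphic function $\phi$. Substituting, we get $s_2=a\big(\sigma+a\,\omega(a,b)\big)$, where $\omega$ is a unit. Thus either $a=0$, or $a=\sigma\chi(b)$ for a unit $\chi$.

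Now impose $\beta=b^2-\epsilon$. The first case gives $b^2=\epsilon$. The second gives
$$b^2-\epsilon-\sigma\theta(b)=0,\qquad\text{where }\theta\equiv\chi\lambda\pmod\sigma.$$
As a function of $b$, the left side has a unique critical point near $0$, and this point is divisible by $\sigma$. The critical value is therefore $-\epsilon+\sigma\lambda'$, where $\lambda'$ is congruent modulo $\sigma$ to a unit times $\lambda$. So $\epsilon,\sigma,\lambda'$ are part of a coordinate system, and the four zeros are distinct exactly when
$$\epsilon\,\sigma\,(\epsilon-\sigma\lambda')\ne0.$$

This polynomial is weighted homogeneous with positive weights. Hence the complement of its zero set in a polydisc is homotopy equivalent to the complement in $\mathbb C^3$. The functions $\sigma$, $\epsilon/\sigma$ and $\epsilon/\sigma-\lambda'$ identify the latter with $(\mathbb C^*)^3$. ∎

### 5.4. The kernel is central

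Consider affine lines $\{s+\tau v:\tau\in\mathbb C\}$ in $V_0$. Those meeting the quadric $\det\mathsf M=0$ in exactly two points, both in $\mathcal W$, form an open set in the classical topology. This set is nonempty: join two sections near $s^*$ with matrices $\left(\begin{smallmatrix}\kappa&1\\0&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\0&\kappa\end{smallmatrix}\right)$, for small $\kappa\ne0$.

By Baire's theorem, we can choose a line in this open set such that:

1. the section $v$ is ordinary, and $s+\tau v$ is ordinary except at finitely many values $\tau_1,\dots,\tau_k$;
2. each $s+\tau_iv$ either lies in $\mathcal W$ or has exactly two degenerate zeros, both of type $A_1$;
3. for every $n$, loops in the line $\iota_{\epsilon_n}(s+\mathbb Cv)$ generate $\pi_1(V_{\epsilon_n}\setminus\Delta)$.

For each $n$, the third condition holds for a general line by Zariski's theorem [HL].

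Put $\Phi(\epsilon,\tau)=\iota_\epsilon(s+\tau v)$. By (1) and Lemma 5.2, each point $(0,s+\tau_iv)$ has a connected neighbourhood $\mathcal W_i\subset\mathcal V$ such that $\pi_1(\mathcal W_i\setminus\Delta')$ has abelian image in $G$. Choose small disjoint closed discs $D_i$ about the $\tau_i$, so that $(\epsilon,\Phi(\epsilon,\tau))\in\mathcal W_i$ for all $\tau\in D_i$ and all small $\epsilon$. Let $K\subset\mathbb C$ be the complement of their interiors.

For all sufficiently small $\epsilon\ne0$ and all $\tau\in K$, we have $\Phi(\epsilon,\tau)\notin\Delta$. Indeed, a section close to an ordinary one has total multiplicity 2 near $c$ and nondegenerate zeros elsewhere. If it lies in $V_\epsilon$, it already has the two distinct zeros $(0,\pm\sqrt\epsilon)$ near $c$. The bound on $\epsilon$ is uniform in $\tau$, because $\Delta$ is a cone, $v$ is ordinary, and $K\cup\{\infty\}$ is compact.

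Fix $\tau_*\in K$, and take $\epsilon=\epsilon_n$ with $n$ large. For $\tau\in K$, let $\mu_\tau$ be the loop
$$\vartheta\mapsto\Phi(e^{\sqrt{-1}\,\vartheta}\epsilon,\tau),\qquad 0\le\vartheta\le2\pi.$$
The loop $\mu=\mu_{\tau_*}$ is a meridian of $\Delta$. Indeed, near $\Phi(0,\tau_*)$ a reduced equation of $\Delta$ is the squared difference of the $b$-coordinates of the two colliding zeros. On $\Phi(\epsilon',\tau_*)$ this equals $4\epsilon'$.

We now use two commutation relations.

- The map $\Phi$ sends $\{|\epsilon'|=|\epsilon|\}\times K$ into $V\setminus\Delta$. So $\mu$ commutes with all loops in $\Phi(\epsilon,K)$. Also, transport along any path in $K$ from $\tau_*$ to $\tau$ takes $\mu$ to $\mu_\tau$.
- For $\tau\in\partial D_i$, both $\mu_\tau$ and all loops in $\Phi(\epsilon,D_i)\setminus\Delta$ come from $\mathcal W_i\setminus\Delta'$. So they commute in $G$.

By van Kampen's theorem, $\mu$ commutes with every loop in $\Phi(\epsilon,\mathbb C)\setminus\Delta$. By condition 3 and the inclusion (5), $\mu$ centralizes $\ker\rho$. The centralizer of a normal subgroup is normal, and the conjugates of $\mu$ generate $G$. Hence $\ker\rho$ is central. This proves Theorem 5.1. ∎

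### 5.5. Proof of Theorem A

By §4, we can choose $Y$ with $U\subset\pi_1(Y)$. By (L), $U$ embeds in $\Pi$. Being perfect, it lies in $[\Pi,\Pi]$, so by Theorem 5.1 it embeds in $\rho(G)$. Since $\ker\rho$ is central, (L) gives an embedding of $U$ in $G$, with image in $[G,G]$.

The group $\pi_1(\mathbb P(V)\setminus\mathbb P(\Delta))$ is the quotient of $G$ by the central cyclic subgroup generated by the loop of scalar multiplication. The defining polynomial of $\Delta$ has winding number $\deg\Delta\ne0$ along this loop. So this cyclic subgroup meets $[G,G]$ trivially, and $U$ embeds in $\pi_1(\mathbb P(V)\setminus\mathbb P(\Delta))$.

Let $C$ be the intersection of $\mathbb P(\Delta)$ with a general plane $\mathbb P^2\subset\mathbb P(V)$. It is irreducible by Bertini's theorem. The plane misses the exceptional set of codimension 3 in §5.1 and is transverse to the remaining strata. So by (1), the singularities of $C$ are nodes and ordinary cusps. Zariski's theorem [HL] gives
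$$\pi_1(\mathbb P^2\setminus C)\cong\pi_1(\mathbb P(V)\setminus\mathbb P(\Delta)),$$
and this group contains $U$.

Finally, let $\ell$ be a line transverse to $C$. By Lemma 4.1, $\pi_1(\mathbb P^2\setminus(C\cup\ell))$ is a central extension of $\pi_1(\mathbb P^2\setminus C)$. It contains $U$ by (L). ∎

## 6. What twisted Alexander polynomials do not see

Let $C$ and $\ell$ be as in Theorem A. Put $\mathcal U=\mathbb P^2\setminus(C\cup\ell)$ and $\pi=\pi_1(\mathcal U)$. The curve $C$ is in general position at infinity, as in [MW].

**Corollary 6.1.** *There is a normal subgroup $N\subset\pi$ that contains every finitely presented group and acts trivially in every finite-dimensional representation of $\pi$ over every field $\mathbb F$. For every such representation $\mathbb V$ and every homomorphism $\varepsilon:\pi\to\mathbb Z$, the twisted Alexander modules satisfy*
$$H_i(\mathcal U;\mathbb F[t^{\pm1}]\otimes\mathbb V)\cong H_i(\pi/N;\mathbb F[t^{\pm1}]\otimes\mathbb V),\qquad i=0,1.$$
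*In particular, all twisted Alexander polynomials of $C$ depend only on $\pi/N$.*

*Proof.* Every finitely presented group embeds in a finitely presented group with no nontrivial finite quotient [Br]. Choose such a group $J\supset U$, embed it in $\pi$, and let $N$ be its normal closure. By Malcev's theorem, every finite-dimensional representation of $\pi$ is trivial on $J$, and hence on $N$.

The group $J$ is perfect, so $N$ is perfect and $\varepsilon(N)=0$. The stated isomorphisms now follow from the five-term exact sequence of $N\to\pi\to\pi/N$. Since $\mathcal U$ has the homotopy type of a finite 2-complex, the module in degree 2 is free and the higher ones vanish. So they contribute no Alexander polynomial. ∎

We have not estimated the degree of $C$. Our construction does not decide residual finiteness for complements of line arrangements.

## References

[ADKY] D. Auroux, S. Donaldson, L. Katzarkov, M. Yotov, *Fundamental groups of complements of plane curves and symplectic invariants*, Topology 43 (2004).

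[BC] M. Baker, D. Cooper, *A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds*, J. Topol. 1 (2008).

[BDM] G. Baumslag, E. Dyer, C. F. Miller III, *On the integral homology of finitely presented groups*, Topology 22 (1983).

[BHC] A. Borel, Harish-Chandra, *Arithmetic subgroups of algebraic groups*, Ann. of Math. 75 (1962).

[Br] M. Bridson, *Controlled embeddings into groups that have no non-trivial finite quotients*, Geom. Topol. Monogr. 1 (1998).

[CF] J. I. Cogolludo-Agustín, V. Florens, *Twisted Alexander polynomials of plane algebraic curves*, J. London Math. Soc. 76 (2007).

[De] P. Deligne, *Le groupe fondamental du complément d'une courbe plane n'ayant que des points doubles ordinaires est abélien (d'après W. Fulton)*, Séminaire Bourbaki, exp. 543.

[DOZ] G. Dethloff, S. Orevkov, M. Zaidenberg, *Plane curves with a big fundamental group of the complement*, arXiv:alg-geom/9607006.

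[DPS] A. Dimca, S. Papadima, A. Suciu, *Non-finiteness properties of fundamental groups of smooth projective varieties*, J. Reine Angew. Math. 629 (2009).

[GM] M. Goresky, R. MacPherson, *Stratified Morse Theory*, Springer, 1988, Part II.

[Hi] G. Higman, *Subgroups of finitely presented groups*, Proc. Roy. Soc. London A 262 (1961).

[HL] H. Hamm, Lê D. T., *Un théorème de Zariski du type de Lefschetz*, Ann. Sci. École Norm. Sup. 6 (1973).

[HW] W. Hu, P. Wu, *Projective surfaces with infinite fundamental group and trivial profinite completion*, arXiv:2611.17847.

[Ka] Y. Kawamata, *Characterization of abelian varieties*, Compositio Math. 43 (1981).

[KK] M. Kapovich, J. Kollár, *Fundamental groups of links of isolated singularities*, J. Amer. Math. Soc. 27 (2014).

[Li] C. Liedtke, *Fundamental groups of Galois closures of generic projections*, Trans. Amer. Math. Soc. 362 (2010).

[LT] C. Llosa Isenrich, R. Tessera, *On the Dehn functions of Kähler groups*, arXiv:1807.03677.

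[Mo] B. Moishezon, *Stable branch curves and braid monodromies*, in Lecture Notes in Math. 862, Springer, 1981.

[MW] L. Maxim, K. T. Wong, *Twisted Alexander invariants of complex hypersurface complements*, arXiv preprint, May 2016.

[No] M. Nori, *Zariski's conjecture and related problems*, Ann. Sci. École Norm. Sup. 16 (1983).

[S1] W. Slofstra, *Tsirelson's problem and an embedding theorem for groups arising from non-local games*, J. Amer. Math. Soc. 33 (2020).

[S2] W. Slofstra, *The set of quantum correlations is not closed*, Forum Math. Pi 7 (2019).

[Te] M. Teicher, *The fundamental group of a $\mathbb{CP}^2$ complement of a branch curve as an extension of a solvable group by a symmetric group*, arXiv:math/9811111.

[To] D. Toledo, *Projective varieties with non-residually finite fundamental group*, Publ. Math. IHÉS 77 (1993).

[YZ] S. Ye, K. Zhu, *Linearity and virtual poly-freeness of the fundamental group of plane curves of degree at most five*, arXiv:2512.08642.

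[Za] O. Zariski, *Algebraic Surfaces*, second supplemented edition, Springer, 1971.
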